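\documentclass[12pt,reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbf E}
\renewcommand{\P}{\mathbf P}
\newcommand{\cP}{\mathcal P}
\newcommand{\cN}{\mathcal N}
\newcommand{\cG}{\mathcal G}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\bs}{\mathbf s}
\newcommand{\bS}{\mathbf S}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\vt}{\vartheta}
\newcommand{\tH}{\widetilde H}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{conjecture}[theorem]{Conjecture}
\numberwithin{equation}{section}

\begin{document}

\title[Eigenvectors at weak disorder]{Eigenvectors of the 1-dimensional random Schr\"odinger operator at weak disorder}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
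We study the operator $\Delta+\sigma V$ on $n$ sites, where the values of $V$ are independent with mean $0$ and variance $1$. For $\sigma^2$ of order $1/n$, Rifkind and Vir\'ag found that a typical eigenvector has the shape
$$\exp\bigl(\cZ_t/\sqrt2-|t|/4\bigr),$$
with $\cZ$ a two-sided Brownian motion. We prove that this shape governs the whole range $1/n\ll\sigma^2\ll1$, and also the operator on $\Z$ as $\sigma\to0$, as they conjectured. The potential needs no density. Near most energies, the eigenvalues converge to a Poisson process marked by independent copies of the shape.

The main step is a transversality estimate in the energy. It also shows that the density of states is absolutely continuous, away from the band edges and the band center, for every sufficiently small $\sigma$. This includes Bernoulli potentials.
\end{abstract}

\maketitle

\section{Introduction}

Let $H_n$ be the random tridiagonal matrix
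\begin{equation}\label{model}
H_n=\begin{pmatrix}v_1&1&&\\1&v_2&\ddots&\\&\ddots&\ddots&1\\&&1&v_n\end{pmatrix},
\qquad v_k=\sigma\omega_k .
\end{equation}
Throughout, the $\omega_k$, $k\in\Z$, are independent with mean $0$ and variance $1$, and their squares are uniformly integrable. The last condition holds if they are identically distributed, or if their third absolute moments are bounded. Atoms are allowed.

At $\sigma=0$ the eigenvectors are sine waves, and the eigenvalues are asymptotically distributed by the arcsine density $\rho/2\pi$, where
$$\rho=\rho(E)=(1-E^2/4)^{-1/2}\,\one_{|E|<2}.$$
For fixed $\sigma>0$ and an i.i.d.\ potential, the eigenvectors are localized \cite{CKM}, and under further assumptions the local statistics are Poisson \cite{Min,Han2}. The transition occurs when $n\sigma^2$ is of order one. For constant $n\sigma^2$, Kritchevski, Valk\'o and Vir\'ag \cite{KVV} found the limit of the transfer matrices, and Rifkind and Vir\'ag \cite[Theorem 1.1]{RV} found the shape of a uniformly chosen eigenvector. Here we treat the whole of the remaining weak disorder range,
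\begin{equation}\label{range}
\sigma=\sigma_n\to0,\qquad n\sigma^2\to\infty .
\end{equation}

In this range an eigenvector occupies a vanishing fraction of the box, so we look at it from one of its own sites. Let $\psi^\mu$ be the normalized eigenvector of an eigenvalue $\mu$. A \emph{root} of $\mu$ is a site $k$ sampled with probability $\psi^\mu(k)^2$. The \emph{shape} seen from $k$ is
$$\bs(\mu,k)=\sum_j\psi^\mu(j)^2\,\delta_{\tau(\mu)(j-k)},\qquad \tau=\tau(E)=(\sigma\rho(E))^2 .$$
It lies in the space $\mathcal M$ of probability measures on $\R$, with the weak topology. With $\cZ$ a standard two-sided Brownian motion, put
$$S(t)=\exp\Bigl(\frac{\cZ_t}{\sqrt2}-\frac{|t|}4\Bigr),\qquad \bS=\frac{S(t)\,dt}{\int_\R S}.$$

\begin{theorem}\label{global}
Assume \eqref{range}. Let $E$ have the arcsine law and let $U$ be uniform on $[0,1]$, with $E,U,\cZ$ independent. Then the random measure
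$$\frac1n\sum_\mu\sum_{k=1}^n\psi^\mu(k)^2\,\delta_{(\mu,\,k/n,\,\bs(\mu,k))}$$
converges weakly, in probability, to the law of $(E,U,\bS)$. In particular, for a uniformly chosen eigenvalue $\mu$ with root $k$,
$$(\mu,\,k/n,\,\bs(\mu,k))\Rightarrow(E,U,\bS).$$
\end{theorem}

Both conditions in \eqref{range} are needed. For constant $n\sigma^2$ the shape is cut off by the ends of the box \cite{RV}, and for fixed $\sigma$ it stays on a lattice. Note that the theorem describes the eigenvectors of a single sample, and not only their average over the potential.

Next let $H$ be the corresponding operator on $\ell^2(\Z)$. For a nonconstant i.i.d.\ potential with a finite positive moment, $H$ almost surely has an orthonormal basis of exponentially decaying eigenvectors \cite{CKM}. The following proves Conjecture 1.2 of \cite{RV}.

\begin{theorem}\label{line}
Let the $\omega_k$ be i.i.d. Pick an eigenvalue $\mu$ of $H$ with probability $\psi^\mu(0)^2$. Then $(\mu,\bs(\mu,0))\Rightarrow(E,\bS)$ as $\sigma\to0$.
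\end{theorem}

Theorem \ref{global} comes from a local statement. Give the eigenvalues of $H_n$ conditionally independent roots $k_\mu$, and for $|E|<2$ let
$$\cP_{n,E}=\Bigl\{\Bigl(\frac{n\rho(E)}{2\pi}(\mu-E),\ \frac{k_\mu}n,\ \bs(\mu,k_\mu)\Bigr):\mu\text{ an eigenvalue of }H_n\Bigr\}.$$
Let $\cP$ be the Poisson process on $\R\times[0,1]\times\mathcal M$ with intensity $dx\,du\,\P(\bS\in\cdot)$. Point processes are tested against bounded continuous functions whose support is bounded in the first coordinate.

\begin{theorem}\label{local}
Assume \eqref{range}.
\begin{enumerate}
\item There are sets $\mathcal E_n$, with Lebesgue measure tending to $0$, such that $\cP_{n,E_n}\Rightarrow\cP$ for every sequence $E_n\in(-2,2)\setminus\mathcal E_n$.
\item Suppose that $\sup_k\E|\omega_k|^3<\infty$, and that either
\begin{enumerate}
\item[(a)] $\sigma\log n\to0$, or
\item[(b)] the $\omega_k$ are i.i.d.\ and their law has a nonzero absolutely continuous part.
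\end{enumerate}
Then $\cP_{n,E_n}\Rightarrow\cP$ for every sequence $E_n$ with a limit in $(-2,2)\setminus\{0\}$.
\end{enumerate}
\end{theorem}

For instance, under the moment hypothesis of \cite{RV}, part (2) covers $\sigma=n^{-\alpha}$ for every $0<\alpha<1/2$.

Our method also applies to the density of states, the expected spectral measure of $H$ at $0$. From now on $J=\{E:d\le|E|\le2-d\}$, with $d>0$ fixed but arbitrary.

\begin{theorem}\label{dos}
Let the $\omega_k$ be i.i.d.\ and $1\le q<\infty$. For every sufficiently small $\sigma$, the density of states of $H$ is absolutely continuous on $J$, with density in $L^q(J)$. This density tends to $\rho/2\pi$ in $L^q(J)$ as $\sigma\to0$.
\end{theorem}

The results closest to Theorems \ref{global}--\ref{local} are due to Dumaz and Labb\'e. In \cite{DL1} they prove the analogue of Theorem \ref{local} for the continuum operator with white noise potential, where the phase is a hypoelliptic diffusion. In \cite{DL2} they show that the eigenfunctions of a stochastic Dirac operator on $\R$ have the shape $S$. They also announce a companion paper in which this operator arises from discrete ones at small disorder. We have not seen that paper, and it may overlap with Theorem \ref{line}. Such an operator limit concerns energies at resolution $\sigma^2$, whereas Theorem \ref{local} needs resolution $1/n$, which can be arbitrarily finer. Versions of \cite{RV} for decaying potentials are in \cite{Nak,Han1}, and Ducatez \cite{Duc} describes the tails of eigenvectors at fixed $\sigma$ when the potential has a density.

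For Bernoulli potentials at fixed $\sigma$, Han \cite{Han2} proves Poisson statistics for the eigenvalues, unfolded by the integrated density of states. Bourgain showed that the integrated density of states is H\"older with exponent tending to $1$ as $\sigma\to0$ \cite{B1}, and that it is smooth for a class of small algebraic $\sigma$ \cite{B2}. To our knowledge, absolute continuity for all small $\sigma$ was not known.

Section \ref{s:transfer} sets up the transfer matrices and states the main estimate, Theorem \ref{regular}. Section \ref{s:local} deduces Theorem \ref{local}(1), and Section \ref{s:global} deduces Theorems \ref{global}, \ref{line} and \ref{dos}. The main estimate is proved in Section \ref{s:regular}, and Theorem \ref{local}(2) in Section \ref{s:fixed}. The Appendix contains the averaging computations.

\subsection*{The remaining conjecture}
We expect that the exceptional sets are never needed.

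\begin{conjecture}
The conclusion of Theorem \ref{local}(2) holds under \eqref{range} alone.
\end{conjecture}

We do not prove this. The main case left open is a singular law with $\sigma\log n\not\to0$. At a single prescribed energy there is no parameter left to average over. The question is then close to that of absolute continuity of an individual Furstenberg measure; compare \cite{B2,Kit}, which use arithmetic or separation hypotheses.

\section{Transfer Matrix and Phase}\label{s:transfer}

Constants $c,C>0$ may change from line to line. They depend only on $J$, on the laws of the $\omega_k$, and on any subscripts. The disorder $\sigma$ is small in terms of the same data, and we enlarge $J$ slightly when necessary. We write $N=\lceil\sigma^{-2}\rceil$.

Let $u$ solve $u_{k-1}+u_{k+1}+v_ku_k=Eu_k$. The vector $X_k=(u_k,u_{k+1})$ satisfies
$$X_k=T_kX_{k-1},\qquad T_k=\begin{pmatrix}0&1\\-1&E-v_k\end{pmatrix}.$$
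Let $\vt_k$ be its angle. If $u,u'$ are solutions at energies $E,E'$ with $X_0$ parallel to $X_0'$, then summation by parts gives
\begin{equation}\label{wronski}
|X_m||X'_m|\sin(\vt'_m-\vt_m)=(E'-E)\sum_{j=1}^mu_ju'_j,
\qquad\text{so}\qquad
\partial_E\vt_m=\sum_{j=1}^m\frac{u_j^2}{|X_m|^2}.
\end{equation}

For $|E|<2$ write $E=2\cos p$ with $0<p<\pi$, so that $\rho=1/\sin p$. In the coordinate $W_k=u_k-e^{-ip}u_{k+1}$ a step is a shear followed by a rotation:
\begin{equation}\label{step}
W_k=A_kW_{k-1},\qquad A_kw=e^{-ip}(w+\rho v_k\operatorname{Im}w).
\end{equation}
We call $\theta_k=\arg W_k$ the phase. It satisfies
\begin{equation}\label{phase}
\cot(\theta_k+p)=\cot\theta_{k-1}+\rho v_k=\rho\Bigl(\cos p-\frac{u_{k+1}}{u_k}\Bigr),
\qquad u_k=\rho|W_k|\sin(\theta_k+p).
\end{equation}
Angles are taken modulo $\pi$ unless we follow them continuously in the energy. A real-linear map $A$ of determinant one acts on angles with derivative $|Ae^{i\theta}|^{-2}$. For $E\in J$, the norms $|X_k|$ and $|W_k|$ are comparable, and so are lengths of arcs measured in $\vt$ and in $\theta$.

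All estimates below are uniform in the starting site. They also hold for the recursion run to the left, because reversing the lattice replaces $W$ by its isometric image $-e^{-ip}\overline W$. The next three lemmas are proved in the Appendix. In each of them $E\in J$.

\begin{lemma}\label{moments}
There is $\kappa=\kappa(\sigma)\to0$, with $\kappa=O(\sigma)$ if the third absolute moments are bounded, with the following property. If $A$ is a product of $m$ consecutive steps \eqref{step}, $|w|=1$ and $0\le s\le1$, then
\begin{equation}\label{negmom}
\E|Aw|^{-2s}=\exp\Bigl(-\frac{s(1-s)}4\tau m+O(\sigma^2+\kappa\sigma^2m)\Bigr).
\end{equation}
Also $\E\|A\|^2\le2e^{\tau m}$. The largest norm $\Gamma$ of a product of consecutive $T_k$ within a given stretch of $m$ sites satisfies
\begin{equation}\label{Gamma}
\P(\Gamma>\lambda)\le Ce^{C\sigma^2m}/\lambda .
\end{equation}
\end{lemma}

\begin{lemma}\label{invariance}
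Let $\sigma\to0$. The energy $E$ and the unit vector $W_0$ may vary with $\sigma$.
\begin{enumerate}
\item Suppose $\tau m\to t_0<\infty$. Then the mass of the measure $|W_m|^{-2}\,\P$ tends to $1$. Under this measure, $\sigma^2\sum_{j=1}^mu_j^2\delta_{\tau j}$ converges in law to $\frac12S(t)\one_{[0,t_0]}\,dt$.
\item If $\sigma^2m\to\infty$, then $\theta_m$ converges in law to the uniform distribution.
\end{enumerate}
\end{lemma}

\begin{lemma}\label{tail}
If $X_0$ is independent of the potential and $0\le\ell\le m$, then
$$\E\Bigl(\sigma^2\sum_{j=1}^{m-\ell}\frac{u_j^2}{|X_m|^2}\Bigr)^{1/2}\le Ce^{-c\sigma^2\ell}.$$
\end{lemma}

Weak convergence of the phase does not suffice for our purposes, since an eigenvalue requires two phases to agree exactly. Our main technical result upgrades it to convergence of densities, with no upper bound on $m$.

\begin{theorem}\label{regular}
Let $\vt_0$ be uniform and independent of the potential, and let $f_m(E,\cdot)$ be the density of $\theta_m$ with respect to $d\theta/\pi$. For all $1\le q<\infty$ and $\delta>0$ there are $\sigma_0$ and $t_0$ such that
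$$\int_J\int_0^\pi|f_m(E,\theta)-1|^q\,d\theta\,dE\le\delta
\qquad\text{for all }\sigma\le\sigma_0\text{ and }m\ge t_0/\sigma^2 .$$
\end{theorem}

\section{Local Limits of Rooted Eigenpairs}\label{s:local}

Following the usual route to Poisson statistics \cite{Min,GK}, we compare $H_n$ with a direct sum of independent blocks. We give the blocks random boundary conditions, which makes their eigenvalue intensity explicit.

Consider first a single block, say $B=\{1,\dots,\ell\}$. Let $\tH_B$ be the operator on $B$ with boundary conditions $u_0=\xi u_1$ and $u_{\ell+1}=\xi'u_\ell$. Here $\xi,\xi'$ have positive densities and are independent of each other and of the potential. Standard Cauchy parameters correspond to uniform boundary angles.

For $k\in B$, let $\theta_k^\pm$ and $\vt_k^\pm$ be the phases and angles at $k$ of the solutions obeying the left $(-)$ and the right $(+)$ condition. They depend on the left data $(\xi,v_1,\dots,v_k)$ and the right data $(v_{k+1},\dots,v_\ell,\xi')$, respectively. Let $f_k^\pm$ be the density of $\theta_k^\pm$ at energy $E$, and let $\P^\pm_\theta$ be the law of the corresponding data given $\theta^\pm_k=\theta$. Define
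\begin{equation}\label{Pi}
\Pi_{k,E}=\int_0^\pi2\sin^2(\theta+p)\,f_k^-(\theta)f_k^+(\theta)\;\P^-_\theta\otimes\P^+_\theta\;\frac{d\theta}\pi .
\end{equation}
Under $\Pi_{k,E}$ the two solutions join up to form an eigenvector of $\tH_B$ with eigenvalue $E$.

\begin{lemma}\label{intensity}
For every measurable $G\ge0$,
$$\E\sum_{|\mu|<2}\psi^\mu(k)^2\,G(\mu,\tH_B)=\int_{-2}^2\frac{\rho(E)}{2\pi}\,\Pi_{k,E}\bigl[G(E,\tH_B)\bigr]\,dE ,$$
where the sum is over the eigenvalues of $\tH_B$.
\end{lemma}

Formulas of this kind are classical \cite{CL}; compare \cite{RV,Duc,DL1}. The following quantity controls how far $\Pi_{k,E}$ is from its limit. Fix parameters $t\ge3$ and $\eps>0$. Put $b(k,E)=1$ if $k$ is within distance $2tN$ of an end of $B$, and otherwise
\begin{align*}
b(k,E)={}&\sum_{0\le K\le t}2^{-K}\min\bigl(1,\|f^-_{k-KN}-1\|_2+\|f^+_{k+KN}-1\|_2\bigr)\\
&+\sum_\pm\P\bigl(|\vt_k^\pm(E+\eps)-\vt_k^\pm(E-\eps)|\ge\pi/2\bigr).
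\end{align*}

\begin{lemma}\label{shape}
Consider any sequence along which $\sigma\to0$, $t\to\infty$, $E\in J$ and $b(k,E)\to0$. Then the mass of $\Pi_{k,E}$ tends to $1$, and under $\Pi_{k,E}$ we have $\bs(E,k)\Rightarrow\bS$. Moreover, outside a set whose $\Pi_{k,E}$-measure tends to $0$,
\begin{equation}\label{good}
\sum_{|j-k|>tN}\psi^E(j)^2\le e^{-ct},\qquad\text{and $\tH_B$ has no other eigenvalue within $\eps$ of $E$.}
\end{equation}
\end{lemma}

\begin{lemma}\label{most}
Let $\xi,\xi'$ be standard Cauchy, and let $\sigma\to0$, $t\to\infty$ and $\eps|B|\to0$. Then $\int_Jb(k,E)\,dE\to0$, uniformly over $k$ at distance more than $2tN$ from the ends of $B$.
\end{lemma}

Now assume \eqref{range}, and choose $L,t,\eps$, depending on $n$, with
\begin{equation}\label{scales}
\log(n\sigma^2)\ll t\ll L\ll n\sigma^2,\qquad 1/n\ll\eps\ll\sigma^2/L .
\end{equation}
Cut $\{1,\dots,n\}$ into blocks with between $L/\sigma^2$ and $2L/\sigma^2$ sites. Let $\tH=\bigoplus_B\tH_B$, with independent boundary parameters, and compute $b(k,E)$ in the block of $k$. An eigenpair $(\mu,\psi)$ of $H_n$ is \emph{$\delta$-matched} if $\tH$ has an eigenpair $(\tilde\mu,\tilde\psi)$ with $|\mu-\tilde\mu|\le\delta/n$ and $\|\psi-\tilde\psi\|\le\delta$. For $\delta\le1/2$ this matching is one-to-one, by orthogonality.

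\begin{prop}\label{criterion}
Let $E_n\to E_*$ with $0<|E_*|<2$. Let $I_n=[E_n-R/n,E_n+R/n]$, and let $\cN_n$ be the number of eigenvalues of $H_n$ in $I_n$. Suppose that for every $R>0$,
\begin{equation}\tag{A}
\sum_{k=1}^n\int_{I_n}b(k,E)\,dE\to0 .
\end{equation}
Then $\liminf\E\cN_n\ge R\rho(E_*)/\pi$. Suppose also that for all $R$ and $M$,
\begin{equation}\tag{B}
\limsup\E\min(\cN_n,M)\le R\rho(E_*)/\pi .
\end{equation}
Then $\cP_{n,E_n}\Rightarrow\cP$. Moreover, for every $\delta>0$, all eigenpairs of $H_n$ with eigenvalue in $I_n$ are $\delta$-matched with probability tending to $1$.
\end{prop}

We prove the proposition and Theorem \ref{local}(1) first, and the three lemmas afterwards.

\begin{proof}[Proof of Proposition \ref{criterion}]
By (A) we can choose $\delta_n\to0$ so that, for each $R$, the pairs $(k,E)$ with $b(k,E)\le\delta_n$ make up a fraction $1-o(1)$ of $\{1,\dots,n\}\times I_n$. Give the eigenvalues of $\tH$ independent roots. Call an eigenvalue $\tilde\mu$ with root $k$ \emph{good} if $b(k,\tilde\mu)\le\delta_n$ and \eqref{good} holds for it. Let $\widetilde\cP_n$ be the analogue of $\cP_{n,E_n}$ built from the good eigenvalues.

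By Lemmas \ref{intensity} and \ref{shape}, the intensity of $\widetilde\cP_n$ converges to that of $\cP$. Since $\eps\gg1/n$, a block has at most one good eigenvalue in $I_n$. It has one with probability $O(L/(n\sigma^2))=o(1)$. The blocks are independent, so for a test function $G\ge0$,
$$\E\exp\Bigl(-\sum_{x\in\widetilde\cP_n}G(x)\Bigr)=\prod_B\Bigl(1-\E\sum_{x\in\widetilde\cP_n\text{ from }B}(1-e^{-G(x)})\Bigr)$$
converges to the Laplace functional of $\cP$. Hence $\widetilde\cP_n\Rightarrow\cP$.

Let $(\tilde\mu,\tilde\psi)$ be good with root $k$. Take a cutoff $0\le\chi\le1$ with increments at most $\sigma^2$, equal to $1$ up to distance $tN+1$ from $k$ and to $0$ from distance $2tN$ on. It vanishes at the ends of the block, so \eqref{good} and \eqref{scales} give
\begin{equation}\label{residual}
\|(H_n-\tilde\mu)\chi\tilde\psi\|\le2\sigma^2e^{-ct/2}=o(1/n),\qquad\|\chi\tilde\psi-\tilde\psi\|=o(1).
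\end{equation}
Thus $H_n$ has an eigenvalue within $o(1/n)$ of $\tilde\mu$. The first coordinates of $\cP$ are almost surely distinct and avoid any given point. Therefore, with probability tending to $1$, $\cN_n$ is at least the number $\widetilde\cN_n$ of good eigenvalues in $I_n$. The latter converges to a Poisson variable with mean $R\rho(E_*)/\pi$, which gives the lower bound.

Under (B), the upper limit of $\E\min(\cN_n,M)-\E\min(\widetilde\cN_n,M)$ tends to $0$ as $M\to\infty$. So $\cN_n=\widetilde\cN_n$ with probability tending to $1$, for every $R$. Consequently, for each good $\tilde\mu\in I_n$, one eigenvalue $\mu$ of $H_n$ lies within $o(1/n)$ of it, and $n$ times the distance to all others is bounded below in probability. The spectral theorem and \eqref{residual} now give $\min\|\psi^\mu\pm\tilde\psi\|\to0$ in probability. This is the matching.

Couple the roots of $\frac12$-matched pairs maximally. Those in $I_n$ then agree with probability tending to $1$. At a common root, the two shapes differ by $o(1)$ in total variation and a dilation by $1+o(1)$. Hence $\cP_{n,E_n}\Rightarrow\cP$.
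\end{proof}

\begin{proof}[Proof of Theorem \ref{local}(1)]
Use standard Cauchy boundary parameters. Write $\cN_n(E)$ for the number of eigenvalues in $[E-R/n,E+R/n]$. By Lemma \ref{most} and $t\ll L$,
\begin{equation}\label{bavg}
\frac1n\sum_{k=1}^n\int_Jb(k,E)\,dE\to0
\end{equation}
for every $J$. By Fubini, any subsequence has a further subsequence along which (A) holds with $E_n=E$, for almost every $E\in(-2,2)$ and all $R$. Along it, $\liminf\E\cN_n(E)\ge R\rho(E)/\pi$ almost everywhere. But both sides have the same integral:
$$\int_\R\E\cN_n(E)\,dE=2R=\int_\R\frac{R\rho(E)}\pi\,dE .$$
It follows that
\begin{equation}\label{L1}
\E\cN_n(\cdot)\to R\rho/\pi\quad\text{in }L^1(\R).
\end{equation}
After one more extraction, this holds almost everywhere for all rational $R$, and so for all $R$ by monotonicity. This gives (B), and hence $\cP_{n,E}\Rightarrow\cP$ for almost every $E$.

Let $d_n(E)$ be the distance between the laws of $\cP_{n,E}$ and $\cP$, in a metric for weak convergence. We have shown that $d_n\to0$ in measure. Take $\mathcal E_n=\{d_n>\delta_n\}$ with $\delta_n\to0$ slowly enough.
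\end{proof}

\begin{proof}[Proof of Lemma \ref{intensity}]
Condition on everything except $\xi'$, whose density we call $h$. Let $u$ be the left solution at energy $E$. The eigenvalues are the solutions of $z(E)=\xi'$, where $z=u_{\ell+1}/u_\ell$. By \eqref{wronski}, $z'=\sum_{j\in B}u_j^2/u_\ell^2$. The change of variables $\xi'=z(E)$ turns the conditional expectation of the sum into
$$\int_{-2}^2G\cdot h(z(E))\,\frac{u_k^2}{u_\ell^2}\,dE ,$$
with $G$ evaluated at $\xi'=z(E)$.

At fixed $E$, the map sending the ratio $u_{k+1}/u_k$ of a solution to its ratio $u_{\ell+1}/u_\ell$ has derivative $u_k^2/u_\ell^2$, since Wronskians are constant. So $h(z)u_k^2/u_\ell^2$ is the density, given the potential, of the ratio at $k$ of the right solution, evaluated at the ratio of the left solution. By \eqref{phase}, it equals $\rho\sin^2(\theta+p)/\pi$ times the density of $\theta_k^+$ given the potential, evaluated at $\theta=\theta_k^-$. Now take expectations and condition on $\theta_k^-$.
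\end{proof}

\begin{proof}[Proof of Lemma \ref{shape}]
We may assume that $E$ converges. Since $f_k^\pm\to1$ in $L^2$, deleting either or both of these factors from \eqref{Pi} changes $\Pi=\Pi_{k,E}$ by $o(1)$ in total variation. So its mass tends to $1$. Deleting just one factor shows that
\begin{equation}\label{dominate}
\Pi(\mathcal A)\le2\P(\mathcal A)+o(1)
\end{equation}
uniformly over events $\mathcal A$ that depend only on the left data, or only on the right data.

Normalize the solutions by $|W_k|=1$. Fix $K$, put $k'=k-KN$, and let $A=A_k\cdots A_{k'+1}$. The joint density of $\theta_k^-$ and $(v_j)_{k'<j\le k}$, relative to $(d\theta/\pi)\otimes\P$, is
$$f_{k'}^-(\arg A^{-1}e^{i\theta})\,|A^{-1}e^{i\theta}|^{-2}.$$
Replacing $f_{k'}^-$ by $1$ costs $\|f_{k'}^--1\|_1=o(1)$ in total variation. What remains is the weight in Lemma \ref{invariance}(1), for the recursion run to the left from the phase $\theta$.

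Let $F$ be a bounded continuous function of $\sigma^2\sum_{k'<j\le k}u_j^2\delta_{\tau(j-k)}$. It follows that $\P_\theta^-[F]$ converges, in $L^1(d\theta)$, to the expectation of $F$ for the measure $\frac12S(x)\one_{[-\rho^2K,0]}\,dx$. The same holds on the right, and the two sides are independent given $\theta$. So under $\Pi$,
$$\sigma^2\sum_{|j-k|<KN}u_j^2\delta_{\tau(j-k)}\Rightarrow\tfrac12S(x)\one_{|x|\le\rho^2K}\,dx .$$

By Lemma \ref{tail} and \eqref{dominate}, the sum $\sigma^2\sum_{|j-k|\ge KN}u_j^2$ exceeds $e^{-cK}$ only on a set of $\Pi$-measure at most $Ce^{-cK/2}+o(1)$, uniformly in $K$. Letting $K\to\infty$, the full measure converges to $\frac12S(x)\,dx$, whose mass is positive and finite. Normalizing gives $\bs\Rightarrow\bS$. Taking $K=t$ gives the first half of \eqref{good}.

Finally, the eigenvalues are the energies at which the increasing function $\vt_k^--\vt_k^+$ lies in $\pi\Z$. A second eigenvalue within $\eps$ of $E$ forces one of $\vt_k^\pm$ to change by at least $\pi/2$ across $[E-\eps,E+\eps]$. Apply \eqref{dominate} once more.
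\end{proof}

\begin{proof}[Proof of Lemma \ref{most}]
Theorem \ref{regular} handles the first sum in $b$. For the second, $\tan\vt_k^\pm$ is a rational function of $E$ of degree at most $|B|$. So the monotone function $\vt_k^\pm$ changes by at most $\pi|B|$ over $\R$, and
$$\int_\R|\vt_k^\pm(E+\eps)-\vt_k^\pm(E-\eps)|\,dE\le2\pi\eps|B|\to0.$$
Markov's inequality finishes the proof.
\end{proof}

\section{Proof of Theorems \ref{global}, \ref{line} and \ref{dos}}\label{s:global}

In this section all boundary parameters are standard Cauchy.

\begin{proof}[Proof of Theorem \ref{global}]
Let $\nu_n$ be the random measure in the theorem, $\tilde\nu_n$ its analogue for $\tH$, and $\nu$ the law of $(E,U,\bS)$. Let $G\ge0$ be bounded and continuous. By \eqref{bavg} and Lemmas \ref{intensity} and \ref{shape},
$$\liminf\E\int G\,d\tilde\nu_n\ge\int_{\{E\in J\}}G\,d\nu$$
for every $J$. All these measures have mass one, so $\E\tilde\nu_n\to\nu$. By independence of the blocks, the variance of $\int G\,d\tilde\nu_n$ is at most $\|G\|_\infty^2\sum_B(|B|/n)^2\to0$. So $\tilde\nu_n\to\nu$ in probability.

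Fix $\delta\le1/2$. Let $Y_n(E)$ count the eigenvalues of $H_n$ in $[E-1/n,E+1/n]$ that are not $\delta$-matched. Pass to a subsequence as in the proof of Theorem \ref{local}(1), with $R=1$. For almost every $E$, we have $Y_n(E)\to0$ in probability. Also $Y_n(E)\le\cN_n(E)$, which is uniformly integrable because it converges both in law and in expectation. So $\E Y_n\to0$ almost everywhere, and then in $L^1(\R)$ by \eqref{L1}.

The integral of $\E Y_n$ is $2/n$ times the expected number of unmatched eigenvalues. This number is therefore $o(n)$. For matched eigenvalues in $J$, the root distributions are within $O(\delta)$ in total variation. At a common root, so are the shapes, up to a dilation by $1+o(1)$. Since $\E\tilde\nu_n$ is tight and $\delta$ and $J$ are arbitrary, $\nu_n\to\nu$ in probability.
\end{proof}

\begin{proof}[Proof of Theorem \ref{line}]
The eigenvalues of $H$ are simple, since two square summable solutions have zero Wronskian. For each $\sigma$, exponential decay lets us choose $n\ge\sigma^{-4}$ so large that the following holds with probability at least $1-\sigma$. There is a family of at most $n$ eigenpairs $(\mu,\psi)$ of $H$ such that:
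\begin{itemize}
\item their total weight $\sum\psi(0)^2$ is at least $1-\sigma$;
\item their eigenvalues are more than $n^{-2}$ apart;
\item each of them satisfies $\sum_{|j|\ge n-1}\psi(j)^2\le n^{-8}$.
\end{itemize}

Take $B=\{-n,\dots,n\}$, $k=0$, $t=1/\sigma$ and $\eps=n^{-2}$. Pick an eigenvalue $\tilde\mu$ of $\tH_B$ with probability $\tilde\psi(0)^2$. Lemmas \ref{intensity}--\ref{most}, with the total mass argument of the last proof, show that $(\tilde\mu,\bs(\tilde\mu,0))\Rightarrow(E,\bS)$. They also show that, with probability tending to $1$, no other eigenvalue lies within $\eps$ of $\tilde\mu$.

For $(\mu,\psi)$ in the family, let $P_\mu$ be the spectral projection of $\tH_B$ on $[\mu-\eps/2,\mu+\eps/2]$. We have $\|(\tH_B-\mu)\psi\one_{|j|<n}\|=O(n^{-4})$, and so $\|P_\mu\psi-\psi\|=O(n^{-2})$. In particular $\|P_\mu\delta_0\|^2\ge\psi(0)^2-O(n^{-2})$. The intervals are disjoint, so the pairs for which $P_\mu$ has rank at least two have expected total weight $o(1)$. For the others, the range of $P_\mu$ is spanned by an eigenvector within $O(n^{-2})$ of $\psi$. Hence the two sampled eigenpairs can be coupled so that their difference tends to $0$ in probability.
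\end{proof}

\begin{proof}[Proof of Theorem \ref{dos}]
Take $B=\{-n,\dots,n\}$. By Lemma \ref{intensity}, the expected spectral measure of $\tH_B$ at $0$ has the density
$$\frac{\rho(E)}{2\pi}\int_0^\pi2\sin^2(\theta+p)f_0^-(\theta)f_0^+(\theta)\,\frac{d\theta}\pi$$
on $(-2,2)$. We may assume $q>1$. Given $\delta>0$, Theorem \ref{regular} with exponent $2q$ shows that this density is within $\delta$ of $\rho/2\pi$ in $L^q(J)$, for all small $\sigma$ and all $n\ge t_0/\sigma^2$.

Keep $\sigma$ fixed and let $n\to\infty$. Finitely supported sequences are a core for $H$, so these measures converge weakly to the density of states. The $L^q$ bound passes to the limit on the interior of $J$, and $J$ was arbitrary.
\end{proof}

\section{Regularity of the Phase}\label{s:regular}

Here we prove Theorem \ref{regular}. Throughout, $\vt_0$ is uniform, and $\|x\|$ is the distance from a real number $x$ to $\pi\Z$. Let $\hat u$, $\hat X$ denote the solution normalized by $|\hat X_m|=1$. By \eqref{wronski}, the \emph{slope} of $\vt_m$ in the rescaled energy is
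$$\phi_m=\sigma^2\partial_E\vt_m=\sigma^2\sum_{j=1}^m\hat u_j^2 .$$

The plan is as follows. At each energy, the law of $\vt_m$ has dimension almost one. Given the angle, the slope is still spread out, by a power that does not deteriorate as $\sigma\to0$. So two independent copies of the curve $E\mapsto\vt_m(E)$ usually cross transversally, and integrating in $E$ more than makes up for the missing dimension. The use of transversality in an $L^2$ estimate is borrowed from the theory of Bernoulli convolutions and solenoidal attractors \cite{PS,Tsu}.

The first lemma is a variant of Bourgain's dimension estimate \cite{B1}.

\begin{lemma}\label{arcs}
Let $0<s<1$, $\sigma\le\sigma_0(s)$ and $E\in J$. Let $\beta_j$ be the length of the image of a fixed arc after $j$ steps \eqref{step}, taken in either direction. Then
\begin{equation}\label{arcinc}
|\E\beta_{j'}-\E\beta_j|\le C_s\,\beta_0^s\,e^{-c_s\sigma^2j}\qquad\text{for all }j'\ge j.
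\end{equation}
Consequently, for every $m$ and every arc $I$,
\begin{equation}\label{frostman}
\P(\vt_m\in I)\le C_s|I|^s .
\end{equation}
\end{lemma}

\begin{proof}
By \eqref{negmom}, the derivative of one step has mean $1+O(\sigma^2)$. Integrate it over the current arc or over its complement, whichever is shorter. This gives $|\E\beta_{j+1}-\E\beta_j|\le C\sigma^2\E\sin\beta_j$.

Let $w,w'$ be unit vectors at the ends of the initial arc, and let $A$ be the product of the $j$ steps. Then $\sin\beta_j=\sin\beta_0/(|Aw||Aw'|)$. By Cauchy--Schwarz and \eqref{negmom},
$$\E\sin\beta_j\le\E\sin^s\beta_j\le C\beta_0^se^{-c_s\sigma^2j}.$$
Summing gives \eqref{arcinc}. Finally, $\P(\vt_m\in I)$ is $1/\pi$ times the expected length of the preimage of $I$.
\end{proof}

\begin{lemma}\label{linear}
There is $c_1>0$ such that for all $m$, $E\in J$ and $0<x\le1$,
$$\P\bigl(\|\vt_m(E+\sigma^2x)-\vt_m(E)-x\phi_m(E)\|>x^{1+c_1}\bigr)\le Cx^{c_1}.$$
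\end{lemma}

\begin{proof}
We may assume that $x$ is small. Primes refer to the energy $E+\sigma^2x$. Let $t=b\log(1/x)$ with a small constant $b>0$, and let $\ell=\min(m,\lfloor t/\sigma^2\rfloor)$. Let $\Gamma$ be as in \eqref{Gamma}, for the last $\ell$ sites at energy $E$. By \eqref{Gamma} and Lemma \ref{tail}, outside an event of probability $Cx^c$,
$$\Gamma,\ \phi_m,\ \phi_m'\le x^{-1/20},\qquad\sigma^2\sum_{j\le m-\ell}(\hat u_j^2+\hat u_j'^{\,2})\le x^c .$$

Choose the sign of $\hat u'$ so that the angle $\Delta$ from $\hat X_m$ to $\hat X'_m$ lies in $[-\pi/2,\pi/2]$. By \eqref{wronski}, $\sin\Delta=x\sigma^2\sum_{j\le m}\hat u_j\hat u'_j$, and so $|\Delta|\le2x^{19/20}$. Now run both solutions backward. Each step at the two energies differs by $\sigma^2x$ in norm, so for $m-\ell\le j\le m$,
$$|\hat X'_j-\hat X_j|\le\Gamma|\Delta|+\Gamma\bigl((1+\sigma^2x\Gamma)^\ell-1\bigr)\le x^{4/5}.$$
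Therefore $|\sin\Delta-x\phi_m|\le x\,(t\Gamma x^{4/5}+2x^c)$. Since $|\Delta-\sin\Delta|\le x^2$, the lemma follows.
\end{proof}

The next lemma is the source of the gain. Let $V(y)=(1+y)^{-1/2}\one_{y\ge0}$.

\begin{lemma}\label{slope}
There are an integer $K$ and a constant $c_2>0$ with the following property. Let $\ell$ be a multiple of $KN$, and let $u$ be the solution at $E\in J$ with a prescribed unit vector $X_m$. Put
$$r=|X_{m-\ell}|^2,\qquad Y=\sigma^2\sum_{m-\ell<j\le m}u_j^2 .$$
Then for all $y\in\R$,
$$\E\Bigl[\frac1rV\Bigl(\frac{y-Y}r\Bigr)\Bigr]\le Ce^{-c_2\sigma^2\ell}.$$
\end{lemma}

\begin{proof}
For $z\ge0$ we have $r^{-1}V(z/r)=r^{-1/2}(r+z)^{-1/2}$. So, at the cost of a constant, we may assume instead that $|W_m|=1$ and $r=|W_{m-\ell}|^2$. When two stretches are concatenated, $(r,Y)$ becomes $(rr',Y+rY')$. By the Markov property, it is thus enough to bound the expectation by $V(y)/2$ when $\ell=KN$. This is trivial for $y<0$.

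Let $y\ge0$ and $0<\gamma\le1/4$. Let $\mathbf Q=r^{-1}\P$ and $I_y=[y-\gamma(1+y),y]$. Splitting according to whether $Y\in I_y$ gives
\begin{equation}\label{split}
\frac1{V(y)}\E\Bigl[\frac1rV\Bigl(\frac{y-Y}r\Bigr)\Bigr]\le\gamma^{-1/2}\,\E r^{-1/2}+(1+y)^{1/2}\,\mathbf Q(Y\in I_y).
\end{equation}
By \eqref{negmom}, the first term is at most $C\gamma^{-1/2}e^{-cK}$.

Let $\sigma\to0$ along a sequence on which $E$ converges. By Lemma \ref{invariance}(1), the law of $Y$ under $\mathbf Q$ tends to that of $Y_K=\frac12\int_0^{\rho^2K}S$. As $K\to\infty$, this increases to $Y_\infty=\frac12\int_0^\infty S$. Dufresne's identity \cite{Duf} says that $\int_0^\infty e^{2(\cZ_t-t)}dt$ has the law of $1/(2\mathbf e)$, with $\mathbf e$ a standard exponential variable. By scaling, $Y_\infty$ has the law of $2/\mathbf e$. In particular it has no atoms, and $\P(Y_\infty\ge y)\le2/y$.

We can therefore choose $\gamma$ small, and then $K$ large, so that the first term in \eqref{split} is at most $1/4$ and
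$$(1+y)^{1/2}\,\P(Y_K\in I_y)\le1/8\qquad\text{for all }y\ge0\text{ and }\rho\ge1 .$$
Indeed, the tail bound covers large $y$. For bounded $y$, use the uniform convergence of the distribution function of $Y_K$ to that of $Y_\infty$.

Fix this $K$. For small $\sigma$, \eqref{negmom} with $s=1$ gives $\mathbf Q[Y]\le CK$. By Markov's inequality, the second term in \eqref{split} is at most $1/4$ for $y\ge y_1(K)$. For $y\le y_1(K)$ it is at most $1/4$ once $\sigma$ is small, by weak convergence and compactness.
\end{proof}

\begin{lemma}\label{joint}
There is $0<a\le1/4$ such that the following holds for $1-a\le s<1$ and $\sigma\le\sigma_0(s)$. Let $E\in J$, $0<\eta<1$ and $\sigma^2m\ge\log(1/\eta)$. Then there is an event $\cG$ with $\P(\cG^c)\le C\eta^a$ such that
$$\P\bigl(\cG,\ \vt_m\in I,\ |\phi_m-y|\le\eta\bigr)\le C_s|I|^s\eta^a$$
for all $y\in\R$ and all arcs $I$ with $|I|\le\eta^3$.
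\end{lemma}

\begin{proof}
We may assume that $\eta$ is small. Let $\ell$ be the largest multiple of $KN$ with $\sigma^2\ell\le b\log(1/\eta)$, and let $\Gamma$ refer to the last $\ell$ sites. By \eqref{Gamma} we can fix $0<b\le1$ so that $\P(\Gamma>\eta^{-1/2})\le C\eta^{1/4}$. Put $\lambda=\eta^{-c_2b}$ and
$$\cG=\{\Gamma\le\eta^{-1/2},\ \phi_{m-\ell}\le\lambda\},\qquad a=\min(c_2b,1)/4 .$$
Lemma \ref{tail} gives $\P(\cG^c)\le C\eta^a$.

Let $X^\circ$ be the solution for which $X^\circ_m$ is a unit vector at the center of $I$, and define $r,Y$ from it as in Lemma \ref{slope}. These depend only on the last $\ell$ sites. Suppose that $\cG$ holds and $\vt_m\in I$. With the appropriate sign, for $m-\ell\le j\le m$,
$$\eta^{1/2}\le|X_j^\circ|\le\eta^{-1/2},\qquad|\hat X_j-X_j^\circ|\le\Gamma|I|\le\eta^{5/2}.$$
Hence $\eta\le r\le1/\eta$ and $|\hat X_{m-\ell}|^2\le2r$. Moreover, in the decomposition
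$$\phi_m=\sigma^2\sum_{m-\ell<j\le m}\hat u_j^2+|\hat X_{m-\ell}|^2\phi_{m-\ell},$$
the first term is within $\eta$ of $Y$. If also $|\phi_m-y|\le\eta$, it follows that
$$0\le Z\le6\lambda,\qquad\text{where }Z=(y+2\eta-Y)/r .$$

The event $\mathcal B=\{\Gamma\le\eta^{-1/2},\ 0\le Z\le6\lambda\}$ depends only on the last $\ell$ sites. Condition on them. On $\mathcal B$, the requirement $\vt_m\in I$ confines the independent angle $\vt_{m-\ell}$ to an arc of length at most $2|I|/r$. By \eqref{frostman} and Lemma \ref{slope}, the probability in question is at most
$$C_s|I|^s\,\E[r^{-s};\mathcal B]\le C_s|I|^s\eta^{s-1}\lambda^{1/2}\,\E[r^{-1}V(Z)]\le C_s|I|^s\eta^{s-1}\lambda^{-1/2}.$$
Finally, $\eta^{s-1}\lambda^{-1/2}\le\eta^{-a}\eta^{2a}=\eta^a$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{regular}]
Let $g_m(E,\cdot)$ be the Lebesgue density of $\vt_m(E)$. Fix a smooth even probability density $\chi$ supported in $[-1,1]$. Put $\chi_\delta=\delta^{-1}\chi(\cdot/\delta)$ and $\Psi_\delta=\chi_\delta-\chi_{2\delta}$, viewed on $\R/\pi\Z$. We claim that there is $c_3>0$ such that
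\begin{equation}\label{LP}
\int_J\|\Psi_\delta*g_m(E)\|_1\,dE\le C\delta^{c_3}
\end{equation}
for all $m$, all small $\delta$, and all $\sigma$ below a threshold that does not depend on $m$ or $\delta$.

Set $\eta=\delta^b$ and $h=\delta\eta^{-1-a/2}$. We fix $b>0$ so small that, for small $\delta$,
$$h^{1+c_1}\le\delta^{1+c_1/2},\qquad4h\eta\le\eta^3 .$$
We then take $s=1-ab/4$.

Suppose first that $\sigma^2m<\log(1/\eta)$. Given the potential, the density of $\vt_m$ has total variation at most $\|T_m\cdots T_1\|^2$. By Lemma \ref{moments},
$$\|\Psi_\delta*g_m\|_1\le C\delta\,\E\|T_m\cdots T_1\|^2\le C\delta\eta^{-C}\le C\delta^{1/2},$$
provided $b$ was chosen small enough.

Now suppose that $\sigma^2m\ge\log(1/\eta)$. It is enough to bound the average of the integrand in \eqref{LP} over each interval $[E_0,E_0+\sigma^2h]$ with $E_0\in J$. Write $\vt,\phi$ for the angle and slope at $E_0$. Take $\cG$ from Lemma \ref{joint} at this energy, and let
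$$\cG'=\cG\cap\{\|\vt_m(E_0+\sigma^2h)-\vt-h\phi\|\le\delta\},\qquad
F_x=\E\bigl[\one_{\cG'}\,\Psi_\delta(\,\cdot-\vt-x\phi)\bigr].$$
Translating $\Psi_\delta$ by $z$ changes it by at most $C\min(1,\|z\|/\delta)$ in $L^1$. So Lemmas \ref{linear} and \ref{joint} give, for $0\le x\le h$,
\begin{equation}\label{linearized}
\|\Psi_\delta*g_m(E_0+\sigma^2x)-F_x\|_1\le C(\eta^a+h^{c_1}+\delta^{c_1/2}).
\end{equation}

To bound $F_x$, take an independent copy, marked by a tilde, and put $D=\vt-\tilde\vt$ and $D'=\phi-\tilde\phi$. With $\Phi=\Psi_\delta*\Psi_\delta$,
$$\frac1h\int_0^h\|F_x\|_2^2\,dx=\E\bigl[\one_{\cG'}\one_{\tilde\cG'}\,\mathcal I\bigr],\qquad
\mathcal I=\frac1h\int_0^h\Phi(D+xD')\,dx .$$
The function $\Phi$ is bounded by $C/\delta$, vanishes where $\|\cdot\|>4\delta$, and has integral zero. It therefore has a $\pi$-periodic primitive that is bounded by $C$ and vanishes on the same set.

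If $|D'|>\eta$, evaluating the integral gives
$$|\mathcal I|\le\frac C{h\eta}\bigl(\one_{\|D\|\le4\delta}+\one_{\|D+hD'\|\le4\delta}\bigr).$$
On $\cG'\cap\tilde\cG'$, the second indicator forces the two angles at energy $E_0+\sigma^2h$ to be within $6\delta$ of each other. By \eqref{frostman}, this case contributes at most $C\delta^s/(h\eta)=C\delta^{s-1}\eta^{a/2}$.

If $|D'|\le\eta$, then $|\mathcal I|\le(C/\delta)\one_{\|D\|\le2h\eta}$. Condition on the second copy and apply Lemma \ref{joint}. This case contributes at most $C\delta^{-1}(h\eta)^s\eta^a\le C\delta^{s-1}\eta^{a/2}$.

By the choice of $s$, we have $\delta^{s-1}\eta^{a/2}=\delta^{ab/4}$. Cauchy--Schwarz and \eqref{linearized} now prove \eqref{LP}.

Next, \eqref{frostman} gives $\|\Psi_\delta*g_m\|_\infty\le C_{s'}\delta^{s'-1}$ for any $s'<1$ and $\sigma\le\sigma_0(s')$. Choose $s'$ with $q(1-s')\le c_3/2$ and interpolate with \eqref{LP}. The norm of $\Psi_\delta*g_m$ in $L^q(J\times[0,\pi])$ is then at most $C_q\delta^{c_3/2q}$. Summing over the scales $2^{-j}\delta$, $j\ge1$, we get
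$$\|g_m-\chi_\delta*g_m\|_{L^q(J\times[0,\pi])}\le C_q\delta^{c_3/2q},$$
uniformly in $m$ and in small $\sigma$.

Let $g(E,\cdot)$ be the smooth positive density that $\vt$ has when $\theta$ is uniform. For fixed $\delta$, Lemma \ref{invariance}(2) shows that $\chi_\delta*g_m\to\chi_\delta*g$ uniformly as $\sigma\to0$ and $\sigma^2m\to\infty$. Letting $\delta\to0$ gives $g_m\to g$ in $L^q$. Changing variables from $\vt$ to $\theta$ completes the proof.
\end{proof}

\section{Estimates at a Fixed Energy}\label{s:fixed}

We now prove Theorem \ref{local}(2) by checking (A) and (B) directly. The third absolute moments are bounded in this section, so $\kappa=O(\sigma)$.

\begin{lemma}\label{flat}
Under (a) or (b) there is $L'\gg\log n$ such that $\E|Aw|^{-2}=1+o(1)$. This holds uniformly over $E\in J$, unit vectors $w$, and products $A$ of at most $L'/\sigma^2$ consecutive steps, taken in either direction.
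\end{lemma}

\begin{proof}
Under (a), take $\log n\ll L'\ll1/\sigma$ and use \eqref{negmom}. Under (b) we prove the estimate for products of every length. By reflection, it suffices to treat $F_m(\theta)=\E|A_m\cdots A_1e^{i\theta}|^{-2}$.

The average of $F_m$ over an arc of length $\beta_0=\sigma^2$ is $\E\beta_m/\beta_0$. This is $1+o(1)$ uniformly in $m$: use \eqref{negmom} for $m\le\sigma^{-5/2}$, and \eqref{arcinc} for larger $m$. It remains to control the oscillation of $F_m$ on such an arc.

Let $\alpha>0$ be the mass of the absolutely continuous part of the law of $\omega_1$. Fix an even $r$ with $(1-\alpha)^{r/2}\le1/8$. We couple two copies of the phase, started at $\theta,\theta'$ with $|\theta-\theta'|\le\sigma^2$, for $r$ steps. During this time $\theta_j=\theta-jp+o(1)$ in probability. Of any two consecutive angles $\theta-jp$, at least one is at distance $c$ or more from $\pi\Z$.

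Consider such a step, and suppose the two phases differ by $O(\sigma^2)$. Then so do their cotangents. By \eqref{phase}, the copies merge if their next values of $\omega$ differ by a specified amount of size $O(\sigma)$. Translation is continuous in $L^1$, so we can couple the absolutely continuous parts to make this happen with probability $\alpha-o(1)$. On the singular part, and at all other steps, we use the same $\omega$ for both copies. This keeps their distance $O(\sigma^2)$ with probability $1-o(1)$. So the two laws of $\theta_r$ are within $1/8+o(1)$ in total variation.

Fix $m_*$, and let $M=\max_{m\le m_*}\|F_m-1\|_\infty$, which is finite. The weight $|A_r\cdots A_1e^{i\theta}|^{-2}$ tends to $1$ in probability and in expectation, hence in $L^1$. So for $r\le m\le m_*$,
$$F_m(\theta)=\E F_{m-r}(\theta_r)+o(1)(1+M),$$
and therefore $|F_m(\theta)-F_m(\theta')|\le M/4+o(1)(1+M)$. For $m<r$ we have $F_m=1+o(1)$ by \eqref{negmom}. Together with the averages above, this gives $M\le M/4+o(1)(1+M)$, uniformly in $m_*$. Thus $M=o(1)$.
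\end{proof}

\begin{proof}[Proof of Theorem \ref{local}(2)]
In \eqref{scales} take $L=\min(L'/2,(n\sigma^2)^{1/2})$. Choose the boundary parameters so that the boundary phases of all blocks are uniform at energy $E_n$. At energies in $I_n$ their densities are then $1+o(1)$. By Lemma \ref{flat}, it follows that $f_k^\pm=1+o(1)$ uniformly.

By \eqref{wronski} and Lemma \ref{flat}, we also have $\E|\partial_E\vt_k^\pm|\le CL/\sigma^2$ on $J$. So the probabilities in the definition of $b$ are $O(\eps L/\sigma^2)=o(1)$. Since $t\ll L$, this proves (A).

For (B) we count eigenvalues by the relative phase, as in \cite{KVV,Han2}. Write $I_n=[E',E'']$, and use the coordinate $W$ attached to $E''$ throughout. Start from $u_0=0$, and let $\Theta\ge0$ be the increase of $\theta_n$ as the energy goes from $E'$ to $E''$.

Raise the energy one site at a time, in the order $n,n-1,\dots,1$. By \eqref{phase}, raising it at site $k$ moves $\theta_k$ through an arc of length
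$$\delta_k=\frac{2R\rho}n\bigl(\sin^2(\theta_k+p)+o(1)\bigr),$$
where $\theta_k$ is computed at energy $E'$. This arc is carried to site $n$ by independent steps at energy $E''$. By Lemma \ref{flat} and \eqref{arcinc}, its image has conditional expected length at most $(1+o(1))\delta_k+Ce^{-cL'}$. Here $e^{-cL'}=o(1/n)$. By Lemma \ref{invariance}(2), $\E\sin^2(\theta_k+p)\to1/2$ for $k\gg\sigma^{-2}$. Summing over $k$ gives
$$\E\Theta\le R\rho(E_*)+o(1).$$

Now $\cN_n$ counts the points of $\pi\Z$ in $[\theta_n(E'),\theta_n(E')+\Theta]$. By \eqref{wronski} and Lemma \ref{tail},
$$|\sin\Theta|\le\frac{CR}{n\sigma^2}\bigl(\phi_n(E')\phi_n(E'')\bigr)^{1/2}\to0$$
in probability. Since $\theta_n(E')$ is asymptotically uniform modulo $\pi$, we get $\cN_n-\Theta/\pi\to0$ in probability. This proves (B), and Proposition \ref{criterion} applies.
\end{proof}

\section{Appendix}

We use the standard averaging method for weak disorder \cite{PF}. Put $a_k=\rho v_k$ and
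$$\kappa=\sigma+\sup_k\E\bigl[\omega_k^2\min(1,\sigma|\omega_k|)\bigr].$$
By uniform integrability $\kappa\to0$, and $\kappa=O(\sigma)$ if the third absolute moments are bounded. Write $a=a_k$ and $\theta=\theta_{k-1}$. From \eqref{step} and \eqref{phase},
\begin{align}
|W_k|^2/|W_{k-1}|^2&=1+a\sin2\theta+a^2\sin^2\theta,\label{radial}\\
\theta_k-\theta+p&=-a\sin^2\theta+a^2\sin^3\theta\cos\theta+O(\min(|a|^3,a^2)).\label{angular}
\end{align}
For $E\in J$, both $e^{2ip}$ and $e^{4ip}$ stay away from $1$. So a trigonometric polynomial $Q$ with frequencies in $\{0,\pm2,\pm4\}$ and mean $\bar Q$ can be written as
\begin{equation}\label{corrector}
Q(\theta)-\bar Q=g(\theta)-g(\theta-p),
\end{equation}
where $g$ is another such polynomial, bounded uniformly on $J$.

Suppose that a function $\Lambda(a,\theta)$ satisfies
$$\Lambda=1+aP(\theta)+a^2Q(\theta)+O(\min(|a|^3,a^2)),$$
with $P$ bounded and $Q$ as above. Put $h=1+\tau g$. Since $\E a=0$, $\E a^2=\tau$ and $\theta_k=\theta-p+O(|a|)$, we obtain
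\begin{equation}\label{onestep}
\E\bigl[\Lambda(a_k,\theta)\,h(\theta_k)\bigm|\theta_{k-1}=\theta\bigr]=h(\theta)\bigl(1+\tau\bar Q+O(\kappa\sigma^2)\bigr).
\end{equation}

\begin{proof}[Proof of Lemma \ref{moments}]
Let $\Lambda$ be the right side of \eqref{radial} raised to the power $-s$. It is at most $2+a^2$, so it has the required expansion, with
$$Q=-s\sin^2\theta+\tfrac12s(s+1)\sin^22\theta,\qquad\bar Q=-\tfrac14s(1-s).$$
Iterating \eqref{onestep} and using $h=1+O(\sigma^2)$ gives \eqref{negmom}.

By \eqref{radial}, $|W_k|^2$ is a submartingale whose mean grows by a factor of at most $1+\tau$ per step. This bounds $\E\|A\|^2$. Any product within a stretch is a quotient of two initial products, and a $2\times2$ matrix of determinant one has the same norm as its inverse. So Doob's inequality gives \eqref{Gamma}.
\end{proof}

\begin{proof}[Proof of Lemma \ref{invariance}]
(1) Uniform integrability gives $\max_{k\le m}|a_k|\to0$ in probability. It also shows that the martingale $\sum(a_k^2-\tau)Q(\theta_{k-1})$ tends to $0$ uniformly in probability. By \eqref{corrector}, the sum $\tau\sum(Q(\theta_{k-1})-\bar Q)$ telescopes up to an error $O(\tau\sum|a_k|)$, so it tends to $0$ as well.

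By \eqref{radial}, the increments of $\log|W_k|^2$ for small $a$ are
$$a\sin2\theta+a^2(\sin^2\theta-\tfrac12\sin^22\theta)+O(|a|^3).$$
The means of $\sin^22\theta$ and $\sin^2\theta-\frac12\sin^22\theta$ are $1/2$ and $1/4$. The martingale functional central limit theorem therefore gives, under $\P$ and uniformly on $[0,t_0]$,
$$\log|W_{\lfloor t/\tau\rfloor}|^2\Rightarrow t/4+\cZ_t/\sqrt2 .$$

We have $\sigma^2u_j^2=\tau|W_j|^2\sin^2(\theta_j+p)$. Summation by parts with \eqref{corrector} replaces the last factor by $1/2$ in all partial sums, with an error that tends to $0$ in probability.

The weight $|W_m|^{-2}$ converges jointly to $\exp(-\cZ_{t_0}/\sqrt2-t_0/4)$, which has mean one. Its own mean tends to one by \eqref{negmom}, so it is uniformly integrable. By Girsanov's theorem, the limiting weight changes the drift $1/4$ into $-1/4$.

(2) Fix an integer $j\ne0$ and take $\Lambda=e^{2ij(\theta_k-\theta+p)}$. By \eqref{angular},
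$$Q=2ij\sin^3\theta\cos\theta-2j^2\sin^4\theta,\qquad\bar Q=-3j^2/4 .$$
By \eqref{onestep}, the numbers $y_k=e^{2ijkp}\,\E[e^{2ij\theta_k}h(\theta_k)]$ satisfy
$$y_k=(1-3j^2\tau/4)\,y_{k-1}+O_j(\kappa\sigma^2).$$
Hence $|y_m|\le Ce^{-c\sigma^2m}+O_j(\kappa)\to0$. So all nonzero Fourier coefficients of the law of $\theta_m$ tend to zero.
\end{proof}

\begin{proof}[Proof of Lemma \ref{tail}]
Cut $\{1,\dots,m-\ell\}$ into intervals of $N$ sites, starting from the right; the last one may be shorter. For an interval with right end $k$, let $Z=\sigma^2\sum u_j^2/|X_k|^2$, summed over that interval. By \eqref{negmom} with $s=1$, we have $\E Z\le C$. Condition on $X_0$ and the sites up to $k$, and use \eqref{negmom} with $s=1/2$:
$$\E\bigl[Z^{1/2}|X_k|/|X_m|\bigr]\le Ce^{-c\sigma^2(m-k)}.$$
Summing over the intervals, and using subadditivity of the square root, gives the lemma.
\end{proof}

\begin{thebibliography}{99}

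\bibitem{B1} J. Bourgain, On the Furstenberg measure and density of states for the Anderson--Bernoulli model at small disorder, \emph{J. Anal. Math.} 117 (2012), 273--295.

\bibitem{B2} J. Bourgain, An application of group expansion to the Anderson--Bernoulli model, \emph{Geom. Funct. Anal.} 24 (2014), 49--62.

\bibitem{CKM} R. Carmona, A. Klein and F. Martinelli, Anderson localization for Bernoulli and other singular potentials, \emph{Comm. Math. Phys.} 108 (1987), 41--66.

\bibitem{CL} R. Carmona and J. Lacroix, \emph{Spectral Theory of Random Schr\"odinger Operators}, Birkh\"auser, 1990.

\bibitem{Duc} R. Ducatez, A forward--backward random process for the spectrum of 1D Anderson operators, arXiv:1711.11302.

\bibitem{Duf} D. Dufresne, The distribution of a perpetuity, with applications to risk theory and pension funding, \emph{Scand. Actuar. J.} (1990), 39--79.

\bibitem{DL1} L. Dumaz and C. Labb\'e, Localization crossover for the continuous Anderson Hamiltonian in 1-d, arXiv:2102.09316.

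\bibitem{DL2} L. Dumaz and C. Labb\'e, The 1d stochastic Dirac operator, arXiv:2611.25233.

\bibitem{GK} F. Germinet and F. Klopp, Spectral statistics for random Schr\"odinger operators in the localized regime, \emph{J. Eur. Math. Soc.} 16 (2014), 1967--2031.

\bibitem{Han1} Y. Han, More scaling limits for 1d random Schr\"odinger operators with critically decaying and vanishing potentials, arXiv:2305.08205.

\bibitem{Han2} Y. Han, Poisson statistics for one-dimensional Anderson--Bernoulli Schr\"odinger operators, arXiv:2610.21268.

\bibitem{Kit} S. Kittle, Absolutely continuous Furstenberg measures, arXiv:2305.05757.

\bibitem{KVV} E. Kritchevski, B. Valk\'o and B. Vir\'ag, The scaling limit of the critical one-dimensional random Schr\"odinger operator, \emph{Comm. Math. Phys.} 314 (2012), 775--806.

\bibitem{Min} N. Minami, Local fluctuation of the spectrum of a multidimensional Anderson tight binding model, \emph{Comm. Math. Phys.} 177 (1996), 709--725.

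\bibitem{Nak} F. Nakano, Shape of eigenvectors for the decaying potential model, arXiv:2203.03125.

\bibitem{PF} L. Pastur and A. Figotin, \emph{Spectra of Random and Almost-Periodic Operators}, Springer, 1992.

\bibitem{PS} Y. Peres and B. Solomyak, Absolute continuity of Bernoulli convolutions, a simple proof, \emph{Math. Res. Lett.} 3 (1996), 231--239.

\bibitem{RV} B. Rifkind and B. Vir\'ag, Eigenvectors of the 1-dimensional critical random Schr\"odinger operator, \emph{Geom. Funct. Anal.} 28 (2018); arXiv:1605.00118.

\bibitem{Tsu} M. Tsujii, Fat solenoidal attractors, \emph{Nonlinearity} 14 (2001), 1011--1027.

\end{thebibliography}

\end{document}
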